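\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\Hp{{\mathbb H}^{+}}
\def\Hm{{\mathbb H}^{-}}
\def\PP{{\mathbb P}}
\def\cP{{\mathcal P}}
\def\m{{\mathfrak m}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Pressure and dimension for typical quadratic Siegel discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for Lebesgue almost every $\theta$ the boundary of the Siegel disc of $e^{2\pi i\theta}z+z^2$ has one and the same Hausdorff dimension. This number equals the box dimension, lies strictly between one and two, and is the zero of a pressure function that does not depend on $\theta$. The same function gives the multifractal spectrum of harmonic measure.
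\end{abstract}

\maketitle

\section{Introduction}

Two subjects meet in this paper. The first is the geometry of Siegel discs. For Lebesgue almost every $\theta\in(0,1)$, the polynomial
\[ f_\theta(z)=e^{2\pi i\theta}z+z^2 \]
is conformally conjugate to a rotation on a maximal domain $\Delta_\theta\ni0$. The boundary of this domain is well understood when $\theta$ is of bounded type. By the work of Douady, Ghys, Herman and \'Swi\c{a}tek it is then a quasicircle through the critical point (see \cite{do}). McMullen \cite{mc} proved that its fine structure is universal, and Graczyk and Jones \cite{gj} proved that its Hausdorff dimension is larger than one. However, the numbers of bounded type have measure zero, and outside this class the boundary is very sensitive to the arithmetic of $\theta$. It can be a smooth curve \cite{abc}, while the postcritical set can have dimension two \cite{cdy}.

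Petersen and Zakeri \cite{pz} proved that for almost every $\theta$ the boundary is a Jordan curve of zero area through the critical point. More recently, Dudko and Lyubich \cite{dl} obtained a priori bounds for all rotation numbers, and Dudko, Lim and Lyubich \cite{dll} proved that the corresponding renormalisation attractor is rigid. To the best of our knowledge, the basic questions about the dimension of a typical boundary have remained open: whether it depends on $\theta$, whether the Hausdorff and box dimensions agree, and whether the theorem of Graczyk and Jones persists.

The second subject is thermodynamic formalism. Bowen \cite{bo} expressed the dimension of certain quasicircles as the zero of a pressure. For this method to work, the sizes of the cylinders need only be multiplicative up to a constant. Such \emph{almost-additive} sequences were studied by Barreira \cite{ba} and, over countable alphabets, by Iommi and Yayama \cite{iy}, who also proved a Bowen formula in that setting. We use the technique of gluing almost multiplicative partition functions, but the theorems in those papers do not apply here. The dynamics on $\partial\Delta_\theta$ has zero entropy, the rule that subdivides the cylinders changes with the level, and the errors in our gluing estimates are unbounded.

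Our purpose is to answer the three questions above. Let $q_n$ be the denominators of the convergents of $\theta$. Cut $\partial\Delta_\theta$ into arcs $J$ at the first $q_n+q_{n+1}$ points of the backward orbit of the critical point on this curve. We prove that there is a convex function $P$ such that, for almost every $\theta$ and every $t\in\R$,
\[ \lim_{n\to\infty}\frac1n\log\sum_J(\diam J)^t=P(t) \]
(see Theorem \ref{pressure}). This function has a unique zero $t_*$. Our main result (Theorem \ref{main}) is that
\[ \dim_H\partial\Delta_\theta=\dim_B\partial\Delta_\theta=t_*\in(1,2)
\quad\text{for almost every }\theta . \]
We also show that the multifractal spectrum of harmonic measure is almost surely independent of $\theta$, and is a Legendre transform of $P$ (see Theorem \ref{spectrum}).

We rely on the surgery of \cite{pz} and on the renormalisation theory of critical circle maps, which are recalled in Section \ref{sec:def}. The surgery is not quasiconformal, so it gives no direct way of transferring dimensions. We bound its distortion at each scale by a function on the shift space of continued fraction digits which has moments of all orders (Section \ref{sec:area}). It follows that the partition functions are almost-additive with an \emph{integrable} error (Section \ref{sec:add}). We then show that each block of levels is asymptotically determined by the nearby digits (Section \ref{sec:lim}), and the ergodic theorem produces the pressure (Section \ref{sec:pres}).

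The method does not give the numerical value of $t_*$. It would also be interesting to know whether $P$ is analytic.

\section{The Blaschke model and the partition function}\label{sec:def}

The letters $C,c>0$ and $\lambda\in(0,1)$ denote universal constants, which may change from line to line. We write $A\asymp A'$ if $cA'\le A\le CA'$. The upper and lower half-planes are $\Hp$ and $\Hm$, and $\D(x,r)$ is a Euclidean disc.

Let $(\Sigma,\sigma)$ be the two-sided full shift on $\N=\{1,2,\dots\}$. To $\omega=(a_k)_{k\in\Z}$ we associate $\theta=[a_1,a_2,\dots]$, its convergents $p_n/q_n$, and $\delta_n=|q_n\theta-p_n|$. Let $\PP$ be the natural extension of the Gauss measure. It is mixing, and the law of $\theta$ is equivalent to Lebesgue measure.

\begin{defi}
For $\omega\in\Sigma$ and $M\ge1$ set
\[ \Lambda(\omega)=\sup_{k\in\Z}\frac{1+\log a_k}{\log(e+|k|)},\qquad
\Lambda_n=\Lambda(\sigma^n\omega),\qquad \Sigma_M=\{\Lambda\le M\}. \]
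\end{defi}

The sets $\Sigma_M$ are compact. Since $\PP(a_0>x)\le2/x$, we have $\PP(\Lambda>s)\le Ce^{-s}$, so $\Lambda$ has moments of all orders. We always assume that $\Lambda(\omega)<\infty$. From the definition,
\begin{equation}\label{slow}
1\le\Lambda_{n+k}\le2\log(e+|k|)\,\Lambda_n .
\end{equation}
In particular, $\Lambda_n$ and $\log a_n$ are $O(\log n)$.

Choose $\tau$ so that
\[ B(z)=e^{2\pi i\tau}z^2\frac{z-3}{1-3z} \]
has rotation number $\theta$ on the unit circle. Let $F$ be the expression of $B$ in the coordinate $z=e^{2\pi iw}$, in which $\Hp$ covers the punctured unit disc. Integer translations are omitted from the notation. The map $F$ is holomorphic on $|\im w|<1/6$, and depends on $\theta$ only through a real additive constant. Its critical points are the integers, and $F(w)=F(0)+2\pi^2w^3+O(w^5)$. Let $h$ be the increasing homeomorphism of $\R$ that commutes with integer translations and satisfies $h(0)=0$ and $h\circ F=h+\theta$.

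Let $L_n$ be the interval with endpoints $0$ and $h^{-1}(p_n-q_n\theta)$. The dynamical partition $\cP_n$ consists of the \emph{long} atoms $F^{-j}L_n$, $0\le j<q_{n+1}$, and the \emph{short} atoms $F^{-j}L_{n+1}$, $0\le j<q_n$. A short atom is a long atom of the next level. Long atoms are subdivided by pulling back the decomposition
\begin{equation}\label{rule}
L_n=L_{n+2}\cup\bigcup_{0\le i<a_{n+2}}F^{-q_n-iq_{n+1}}L_{n+1}.
\end{equation}
Hence, if $I=F^{-j}L_m$ is an atom of $\cP_n$ and $N\ge n$, then $F^{-j}$ maps the atoms of $\cP_N$ in $L_m$ onto those in $I$. We denote by $I_n(x)$ the atom of $\cP_n$ containing $x$ (the left one if there are two), and by $s_n(x)$ its length.

We need three known results. The first consists of the real bounds of Herman and \'Swi\c{a}tek together with Yoccoz's lemma (see \cite{fm1} and \cite[Sections 2 and 6]{pz}).

\begin{teo}\label{real}
There exists $n_0=n_0(\theta)$ such that for $n\ge n_0$ the following holds. Adjacent atoms $I,I'\in\cP_n$ satisfy $|I|\asymp|I'|$. If $J_1,\dots,J_k$ are the atoms of $\cP_{n+1}$ in $I$, listed in order, then $|J_j|\asymp|I|/\min\{j,k+1-j\}^2$.
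\end{teo}

We enlarge $n_0$ so that $n_0\ge2$ and $s_{n_0}\le1/100$. Every atom splits within two levels. Therefore, for $n\ge n_0$ and $k\ge0$,
\begin{equation}\label{decay}
s_{n+k}(x)\le C\lambda^ks_n(x),\qquad s_{n+1}(x)\ge c\,a_{n+2}^{-2}s_n(x).
\end{equation}
The map $F$ sends every atom other than $L_n,L_{n+1}$ to an atom, and it sends $L_n\cup L_{n+1}$ to a union of two atoms. Writing $\|x\|=\dist(x,\Z)$, we obtain
\begin{equation}\label{image}
s_n(F(x))\asymp|F(I_n(x))|\asymp s_n(x)\big(\|x\|+s_n(x)\big)^2 .
\end{equation}

Let $\zeta_n(\theta)$ be the $n$-th renormalisation of $F$. This is the pair formed by $F^{q_{n+1}}$ on $[0,F^{q_n}(0)]$ and $F^{q_n}$ on $[F^{q_{n+1}}(0),0]$, rescaled linearly so that $F^{q_n}(0)$ becomes $1$. Pairs are compared in the uniform distance. The second result is Yampolsky's theorem on the renormalisation horseshoe \cite{y1,y2} (see also \cite{fm2,ky}).

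\begin{teo}\label{horse}
There is a continuous map $\omega\mapsto\zeta(\omega)$ from $\Sigma$ to the space of normalised analytic critical commuting pairs such that, for every $\omega$,
\[ \lim_{n\to\infty}\dist\big(\zeta_n(\theta),\zeta(\sigma^n\omega)\big)=0 . \]
\end{teo}

The third result is the surgery. Let $Q_n=\{F^{-j}(0):0\le j<q_n\}+\Z$. If $x\in Q_n$ has neighbours $x_-<x<x_+$ in $Q_n$, place a vertex at $x+i(x_+-x_-)/2$. Let $\Gamma_n$ be the polygonal line through these vertices. The vertical segments over $Q_n$ cut the region between $\Gamma_n$ and $\Gamma_{n+1}$ into polygons, called \emph{cells of level $n$}. By Theorem \ref{real}, the height of $\Gamma_{n+1}$ over $x$ is comparable to $s_n(x)$ for $n\ge n_0$. The sets $h(Q_n)$ define a second system of cells in the same way.

The \emph{orbit} of $w\in\C$ is the sequence given by $w_0=w$ and $w_{j+1}=F(w_j)$, stopped at the first point outside $\Hm$. If this point is $w_j\in\Hp$, we say that $w$ \emph{lands at time $j$}. We disregard the countable set of points whose orbit meets a logarithm of $z=3$.

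\begin{teo}[Yoccoz, Petersen and Zakeri \cite{pz}]\label{surgery}
Suppose that $\log a_n=O(\sqrt n)$.
\begin{enumerate}
\item The map $h$ extends to a homeomorphism $H$ of $\Hp$ which commutes with integer translations, is conformal above $\Gamma_0$, and maps each cell quasiconformally onto the corresponding cell, affinely on the edges. After enlarging $n_0$, its dilatation on cells of level $n\ge n_0$ is at most $C(1+\log^2a_{n+1})$.
\item Let $\nu$ be the Beltrami coefficient of $H\circ F^j$ on the set of points that land at time $j$, for $j\ge0$, and let $\nu=0$ elsewhere. There is a homeomorphism $\Phi\in W^{1,1}_{loc}$ of $\C$ with Beltrami coefficient $\nu$, with $\Phi(0)=0$ and $\Phi(w+1)=\Phi(w)+1$, such that
\[ x\mapsto c_\theta e^{2\pi i\Phi(x)} \]
conjugates $F$ on $\R/\Z$ to $f_\theta$ on $\partial\Delta_\theta$. Here $c_\theta$ is the critical point of $f_\theta$.
\end{enumerate}
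\end{teo}

The first part is \cite[Theorem 6.5]{pz}, and the second is the main construction of \cite{pz} in logarithmic coordinates. Let $K=(1+|\nu|)/(1-|\nu|)$. The construction rests on David's theorem \cite{da}: if $e^{pK}$ is locally integrable for some $p>0$, then the Beltrami equation has a homeomorphic $W^{1,1}_{loc}$ solution on each disc, unique up to composition with a conformal map.

\begin{rem}\label{freedom}
We shall modify $H$ inside finitely many cells of level at least $n_0$, at most doubling the bound in (1). This multiplies $K$ by a bounded factor, so the surgery still applies. The restriction of $\Phi$ to $\R$ does not change, since the conjugacy that sends $0$ to $c_\theta$ is unique. All our estimates hold uniformly for these modified extensions.
\end{rem}

\begin{defi}
For an interval $I$ let $d(I)=\diam\Phi(I)$. The \emph{partition function} is
\[ Z_n(t)=\sum_{I\in\cP_n}d(I)^t, \]
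where the atoms are counted modulo $\Z$.
\end{defi}

The curve $\Phi(\R)/\Z$ is bi-Lipschitz equivalent to $\partial\Delta_\theta$, so we may work with $\Phi(\R)$ throughout. We end this section with a standard fact on inverse branches. Let $D_n$ and $D_n'$ be the discs concentric with $L_n$, of diameters $(1+2\eta)|L_n|$ and $(1+\eta)|L_n|$ respectively.

\begin{lema}\label{branch}
There is a universal $\eta>0$ such that, for $n\ge n_0$ and $0\le j<q_{n+1}$, the disc $D_n$ contains no critical value of $F^j$. Hence $F^{-j}$ extends from $L_n$ to a univalent map on $D_n$ that preserves the half-planes. Moreover, $D_n\cap\R$ is covered by $L_n$ and the two atoms of $\cP_{n+1}$ adjacent to it.
\end{lema}

\begin{proof}
These two atoms are $L_{n+1}$ and $F^{-q_n}L_{n+2}$. By Theorem \ref{real} their lengths are comparable to $|L_n|$. Suppose that $n$ is even, the other case being symmetric. Then $h$ maps their union with $L_n$ onto $[-\delta_n-\delta_{n+2},\delta_{n+1}]$. The points $j\theta$ with $1\le j<q_{n+1}$ avoid the larger interval $(-\delta_n-\delta_{n+1},\delta_n)$ modulo $\Z$.
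\end{proof}

\section{An area estimate}\label{sec:area}

The value of $K$ at a point depends on where its orbit lands. In this section we show that an orbit which starts at the scale of $\cP_n$ is exponentially unlikely to move $k$ levels away, in either direction. Petersen and Zakeri proved a global estimate for landing at deep levels, but we need one that is uniform after rescaling. Pulling back a disc near the critical point is McMullen's method \cite{mc}; see also \cite{qqz} for unbounded type.

Set $s_m=\infty$ for $m<n_0$, and define the relative heights
\[ r_m(w)=\frac{|\im w|}{s_m(\re w)},\qquad \rho_m=\min\{r_m,1\}. \]

\begin{lema}\label{height}
Let $m\ge n_0$, $w=x-iy\in\Hm$ and $w'=F(w)$.
\begin{enumerate}
\item On a hyperbolic ball of radius $R$ in either half-plane, $\rho_m$ varies by a factor bounded in terms of $R$.
\item If $r_m(w)\le1$, then $|w'-F(x)|\le Cr_m(w)s_m(F(x))$ and $\rho_m(w')\le Cr_m(w)$.
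\item If $r_m(w)\ge1>r_m(w')$, then the branch of $F^{-1}$ that sends $w'$ to $w$ maps $\D(w',cs_m(\re w'))$ univalently into $\D(w,y/2)$.
\end{enumerate}
\end{lema}

\begin{proof}
Suppose that $r_m$ is small enough, in terms of $R$, at some point of the ball. Then the ball lies over an atom and its two neighbours, and (1) follows from Theorem \ref{real}. Otherwise $\rho_m$ is bounded below on the ball, and (1) is clear.

Suppose that $y\le1/10$ and let $v=y(\|x\|+y)^2$. Then $|F'(w)|y\asymp v$, $|w'-F(x)|\le Cv$, and $F$ is univalent on $\D(w,cy)$. By \eqref{image},
\[ \frac{v}{s_m(F(x))}\asymp r_m(w)\left(\frac{\|x\|+y}{\|x\|+s_m(x)}\right)^2 . \]
This is at most $Cr_m(w)$ if $r_m(w)\le1$, and at least $c$ if $r_m(w)\ge1$. The points $F(x)+iv$ and $\re w'+iv$ are at bounded hyperbolic distance, so we may apply (1) to them. In the first case this gives (2). In the second it gives $v\ge cs_m(\re w')$, and (3) follows from Koebe's theorem.

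If $y>1/10$, only (3) can apply. Then $|\im w'|\le1/100$, so modulo $\Z$ the point $w$ lies in a fixed compact set on which $F$ is locally univalent. This proves (3).
\end{proof}

\begin{defi}
A point $w\in\Hm$ \emph{sees} a set $X$, with constant $A$, if $X$ contains a hyperbolic ball of $\Hm$ of some radius $\varrho\le1$ whose centre is within distance $A\varrho$ of $w$.
\end{defi}

Fix $n\ge n_0$ and $x_0\in\R$, let $l=s_n(x_0)$, and consider the probability measure
\[ d\m(w)=\frac{l^2\,dA(w)}{\pi(l^2+|w-x_0|^2)^2}, \]
where $dA$ denotes area.

\begin{lema}\label{see}
The following statements hold, with constants that depend only on $A$.
\begin{enumerate}
\item The set of points that see a measurable set $X$ with constant $A$ has $\m$-measure at most $C_A\m(X)$.
\item If $w_j\in\Hm$ is on the orbit of $w$ and sees a ball with constant $A$, then $w$ sees the pull-back of this ball along the orbit. The intermediate pull-backs lie in $\Hm$, within hyperbolic distance $A+1$ of the corresponding points of the orbit.
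\item If $m\ge n_0$, $w\in\Hm$ and $A^{-1}\le r_m(w)\le1$, then $w$ sees the set of points that land at a time in $[1,q_{m+1}]$ and satisfy $r_m\asymp1$ along their whole orbit.
\end{enumerate}
\end{lema}

\begin{proof}
The density of $\m$ varies by a bounded factor on hyperbolic balls of bounded radius. Enlarging one of the balls in the definition $5(A+1)$ times therefore multiplies its measure by at most $C_A$. Part (1) follows from Vitali's covering lemma.

The only component of $B^{-1}(\widehat\C\setminus\overline\D)$ outside the unit disc is a topological disc, on which $B$ is a double cover branched at infinity. Hence the inverse branches along an orbit are univalent maps of $\Hm$ into itself. Part (2) follows from the Schwarz lemma and Koebe's theorem.

For (3), write $I_m(\re w)=F^{-j}L$ with $L\in\{L_m,L_{m+1}\}$. Let
\[ V=\D\big(-i\epsilon|L|,\ \epsilon|L|/10\big) \]
for a small universal $\epsilon$. Since $0$ is a cubic critical point, $F(V)$ lies in $\Hp$, and $r_m\asymp1$ on $F(V)$ by \eqref{image}. Let $0\le s\le j$. By Lemma \ref{branch} and Koebe's theorem, $F^{-s}V$ lies in $\Hm$, over the atom $F^{-s}L$ and its neighbours. Its inner radius and the heights of its points are comparable to $|F^{-s}L|$. Thus $r_m\asymp1$ on all these sets, and $w$ sees $F^{-j}V$.
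\end{proof}

For $k\ge0$ consider the band
\[ U_k=\{w: s_{n+k}(\re w)\le|\im w|<s_{n-k}(\re w)\}=\{r_{n-k}<1\le r_{n+k}\}. \]
Let $E_k$ be the set of points whose orbit is not contained in $U_k$.

\begin{prop}\label{exit}
For every $k\ge0$ we have $\m(E_k)\le C\lambda^k$.
\end{prop}

\begin{proof}
By Theorem \ref{real} and \eqref{decay}, we have $s_{n+k}(x)\le C\lambda^k(l+|x-x_0|)$ for every $x$. We also have $s_{n-k}(x)\ge c\lambda^{-k}l$ when $|x-x_0|\le c\lambda^{-k}l$. Integrating the density, we get
\begin{equation}\label{start}
\m(\C\setminus U_k)\le C\lambda^k .
\end{equation}

\begin{claim}
There is a universal $p$ such that, for $k\ge p$, every $w\in E_k\cap U_k$ sees $E_{k-p}\setminus E_{k+p}$ with a universal constant.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $w_j$, $j\ge1$, be the first point of the orbit outside $U_k$. There are two ways to leave the band.

Suppose that $r_m(w_j)\ge1$ for $m=n-k$. Then $m\ge n_0$, and $c\le r_m(w_{j-1})<1$ by Lemma \ref{height}(2). We apply Lemma \ref{see}(3) to $w_{j-1}$.

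Suppose instead that $r_m(w_j)<1$ for $m=n+k$. Let $s=cs_m(\re w_j)$, where $c$ is as in Lemma \ref{height}(3) and is so small that $\D(w_j,s)$ lies over three consecutive atoms. If $\im w_j<-s/8$, we apply Lemma \ref{see}(3) to $w_j$. Otherwise the disc $\D(w_j+is/2,s/4)$ lies in $\Hp$, and $r_m\asymp1$ on it. By Lemma \ref{height}(3) and Koebe's theorem, $w_{j-1}$ sees its preimage.

In each case we pull back to $w$ by Lemma \ref{see}(2). We find that $w$ sees a set of points whose orbits consist of two parts. The first part, which may be empty, stays within bounded hyperbolic distance of $U_k$. The second is non-empty, satisfies $r_m\asymp1$, and ends in $\Hp$. By Lemma \ref{height}(1) and \eqref{decay}, if $p$ is large then both parts lie in $U_{k+p}$, and the second lies outside $U_{k-p}$.
\end{proof}

Let $e_k=\m(E_k)$. The Claim, Lemma \ref{see}(1) and \eqref{start} give
\[ e_{k+p}\le e_k\le C(e_{k-p}-e_{k+p})+C\lambda^k . \]
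Hence $e_{k+p}\le\frac{C}{1+C}e_{k-p}+\lambda^k$, and the result follows by iteration.
\end{proof}

Denote by $\overline K(w,r)$ the mean value of $K$ on $\D(w,r)$.

\begin{coro}\label{mean}
There exists $n_1=n_1(\omega)\ge n_0$ with the following property. If $n\ge n_1$, $R\ge2$, $\D(w,r)\subset\D(x_0,Rl)$ and $r\ge l/R$, then
\[ \overline K(w,r)\le C\Lambda_n^2\log R . \]
Moreover, $\int e^K\,d\m$ is bounded in terms of $\Lambda_n$.
\end{coro}

\begin{proof}
A cell that meets $U_k$ either has level within $k+C$ of $n$, or has level less than $n_0$. The second case requires $k\ge n-n_0-C$, and the dilatation of $H$ on such cells is bounded in terms of $\theta$. So, if $n$ is large, Theorem \ref{surgery} gives
\[ K\le C\Lambda_n^2\log^2(e+k)\quad\text{outside }E_k,\text{ for every }k\ge0 . \]
By Proposition \ref{exit} this bounds $\int e^Kd\m$. The proportion of $\D(w,r)$ occupied by $E_k$ is at most $\min\{1,CR^6\lambda^k\}$. Summing over $k$ and using $\log^2(e+k)\le C(1+k)$, we obtain the bound on the mean.
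\end{proof}

\section{Almost-additivity}\label{sec:add}

We now turn Corollary \ref{mean} into estimates for the curve $\Phi(\R)$. The tool is the classical length-area method (compare \cite[Chapter 20]{aim}).

\begin{lema}\label{la}
Let $x\in\C$ and $r>0$.
\begin{enumerate}
\item For $1<\kappa\le2$, the image of $\{r<|w-x|<\kappa r\}$ under $\Phi$ has modulus at least $c(\kappa-1)^2/\overline K(x,2r)$.
\item We have
\[ \max_{|w-x|=2r}|\Phi(w)-\Phi(x)|\le e^{C\overline K(x,6r)}\min_{|w-x|=r}|\Phi(w)-\Phi(x)| . \]
\end{enumerate}
\end{lema}

\begin{proof}
Consider a family of concentric circles contained in a disc $V$, whose radii fill an interval of length $\ell$. Suppose that their images have length at least one in a metric $\xi|dz|$. The map $\Phi$ is absolutely continuous on almost all of these circles, and $|D\Phi|^2\le KJ_\Phi$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
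\ell^2\le\left(\int_V(\xi\circ\Phi)|D\Phi|\,dA\right)^2\le\int_VK\,dA\int_\C\xi^2\,dA .
\end{equation}
This proves (1).

Let $a<b$ be the minimum and the maximum in (2), attained at $x'$ and $x''$ respectively. The set $\{|\Phi-\Phi(x)|\le a\}$ is connected and contains $x$ and $x'$. The set $\{|\Phi-\Phi(x)|\ge b\}$ is connected, unbounded, and contains $x''$. For one of the two points $z=x''\pm(x'-x)/2$, the squares of $|z-x|$ and $|z-x'|$ differ by at least $r^2$. These two distances therefore differ by at least $r/6$, and both are at least $|z-x''|$. Every circle about $z$ of intermediate radius meets both sets and lies in $\D(x,6r)$. Apply \eqref{cs} with
\[ \xi(u)=\frac{1}{|u-\Phi(x)|\log(b/a)}\quad\text{for }a<|u-\Phi(x)|<b, \]
and $\xi=0$ elsewhere. This gives $\log(b/a)\le C\overline K(x,6r)$.
\end{proof}

Let $Y_n=C\Lambda_n^4$, with $C$ large. By \eqref{slow} we have $Y_n=o(n)$. For $I\in\cP_n$, let $I^*$ be the union of $I$ and its two neighbours.

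\begin{lema}\label{geom}
Let $n\ge n_1$, and let $I=F^{-j}L_m$ be an atom of $\cP_n$, with $m\in\{n,n+1\}$.
\begin{enumerate}
\item If $J\in\cP_{n+1}$ and $x\in J\subset I$, then $d(J)$ and $\dist(\Phi(x),\Phi(\R\setminus I^*))$ are both at least $e^{-Y_n}d(I^*)$.
\item On $\Phi(D_m\cap\R)$, the map $\Phi\circ F^{-j}\circ\Phi^{-1}$ agrees with a univalent map defined on $\Phi(D_m)$. For every interval $J\subset L_m$,
\[ e^{-Y_n}\frac{d(J)}{d(L_m)}\le\frac{d(F^{-j}J)}{d(I)}\le e^{Y_n}\frac{d(J)}{d(L_m)} . \]
\item For $\PP$-almost every $\omega$ and all large $n$, every $I\in\cP_n$ satisfies $e^{-Cn}\le d(I)\le e^{-cn}$.
\end{enumerate}
\end{lema}

\begin{proof}
By \eqref{decay}, $\log(|I^*|/|J|)\le C\Lambda_n$. So we can pass from the radius $c|J|$ to a radius larger than $|I^*|$ by at most $C\Lambda_n$ doublings. By Corollary \ref{mean} and Lemma \ref{la}(2), applied at $x$, each doubling costs a factor of at most $\exp(C\Lambda_n^3)$. This proves (1).

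By Lemma \ref{branch}, the simply connected domain $c_\theta\exp(2\pi i\Phi(D_m))$ contains neither $0$ nor a critical value of $f_\theta^j$. The univalent map in (2) is the appropriate branch of $f_\theta^{-j}$, written in the logarithmic coordinate. By Lemma \ref{la}(1), the arc $\Phi(L_m)$ is surrounded in $\Phi(D_m)$ by an annulus of modulus at least $c\Lambda_n^{-2}$. By Gr\"otzsch's extremal theorem, its hyperbolic diameter is at most $C\Lambda_n^2$. By Koebe's theorem, the moduli of the difference quotients of a univalent map vary on such a set by a factor of at most $\exp(C\Lambda_n^2)$. This proves (2).

The lower bound in (3) follows from (1) and the ergodic theorem. For the upper bound, take $x$ in the interior of $I$. By \eqref{decay} there is a universal $p$ for which the annuli
\[ \{s_k(x)<|w-x|<2s_k(x)\},\qquad k\in p\N,\quad n_1\le k\le n, \]
are disjoint. They surround $I$, and their images lie in a set of diameter bounded in terms of $\omega$. The moduli of these images add up to at least $c\sum_k\Lambda_k^{-2}$. By the ergodic theorem this is at least $cn$ for large $n$, and the result follows.
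\end{proof}

For $I\in\cP_n$ and $N\ge n$ define
\[ S_N(I,t)=\sum_{J\in\cP_N,\ J\subset I}\left(\frac{d(J)}{d(I)}\right)^t,\qquad W_{n,N}(t)=S_N(L_n,t). \]
We write $A\approx_nA'$ if $|\log(A/A')|\le C(1+|t|)\Lambda_n^4$. The next result is the almost-additivity of the partition functions. Note that the error depends only on the level at which the gluing takes place.

\begin{prop}\label{add}
If $n_1\le n\le N$ and $I\in\cP_n$, then $S_N(I,t)\approx_nW_{n,N}(t)$. Consequently,
\[ Z_N(t)\approx_nZ_n(t)\,W_{n,N}(t). \]
\end{prop}

\begin{proof}
By Lemma \ref{geom}(2), $S_N(I,t)\approx_nW_{n,N}$ if $I$ is long, and $S_N(I,t)\approx_nW_{n+1,N}$ if $I$ is short and $N>n$. It remains to compare these two quantities. The decomposition \eqref{rule} has at most $e^{C\Lambda_n}$ terms. By Lemma \ref{geom}(1), $W_{n,n+1}\approx_n1=W_{n+1,n+1}$. For $N\ge n+2$, both parts of that lemma give
\[ W_{n,N}\approx_nW_{n+1,N}+W_{n+2,N}. \]
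Since $L_{n+1}$ contains a long atom of $\cP_{n+2}$, they also give
\[ W_{n+2,N}\le e^{C(1+|t|)\Lambda_n^4}\,W_{n+1,N}. \]
Thus $W_{n,N}\approx_nW_{n+1,N}$. Finally, $Z_N(t)=\sum_{I\in\cP_n}d(I)^tS_N(I,t)$.
\end{proof}

\section{Scaling limits}\label{sec:lim}

Almost-additivity does not yet give a limit, because $W_{n,n+m}$ is not a function of $\sigma^n\omega$. In this section we prove that it is asymptotically such a function. Proposition \ref{limit} below is close in content to the rigidity theorem of \cite{dll}, which covers all combinatorics. We derive the statement we need directly from Theorem \ref{horse}.

\begin{defi}
A \emph{scaling sequence} is a sequence of pairs $(\omega^i,n_i)$, with $n_i$ even, such that $\sigma^{n_i}\omega^i$ converges within some $\Sigma_M$ and
\begin{enumerate}
\item $n_i-n_1(\omega^i)\to\infty$ and $d(L_{n_i})\to0$;
\item $\dist\big(\zeta_{n_i-k}(\theta^i),\zeta(\sigma^{n_i-k}\omega^i)\big)\to0$ for every $k\ge0$.
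\end{enumerate}
\end{defi}

By Theorem \ref{horse}, conditions (1) and (2) hold as soon as $n_i$ is large enough in terms of $\omega^i$ and $i$. Fix a scaling sequence with limit $\omega$. The objects $F,h,H,\Phi,L_n,\delta_n$ now refer to $\omega^i$, and we often write $n$ for $n_i$. Let $l_i=|L_{n_i}|$, which tends to zero, and set
\[ h_i(x)=\frac{h(l_ix)}{\delta_{n_i}},\qquad \Phi_i(w)=\frac{\Phi(l_iw)}{\Phi(l_i)} . \]
For each $k\in\Z$ the digit $a_{n_i+k}$ is eventually constant, so $\delta_{n_i+k}/\delta_{n_i}$ has a positive limit. By \eqref{rule}, the partitions $h(\cP_{n_i+k})/\delta_{n_i}$ and the sets $h(Q_{n_i+k})/\delta_{n_i}$ converge locally, and distinct points have distinct limits.

\begin{lema}\label{hlim}
The maps $h_i$ converge locally uniformly to a homeomorphism $h_\infty$ of $\R$.
\end{lema}

\begin{proof}
Fix $k$. After rescaling, the atoms of $\cP_{n+k'}$ in $L_{n-k}\cup L_{n-k+1}$ have lengths bounded below for each $k'$, and uniformly small when $k'$ is large. This follows from \eqref{decay}, and it is also true of their images under $h$. The rescaled intervals $L_{n-k}\cup L_{n-k+1}$ and their images exhaust $\R$ as $k\to\infty$. So the maps $h_i^{\pm1}$ are locally equicontinuous, and every limit is a homeomorphism of $\R$ that fixes $0$ and $-1$.

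For each $k$ the pairs $\zeta_{n_i-k}(\theta^i)$ converge to $\zeta(\sigma^{-k}\omega)$. After a linear change of variable, any limit of $h_i$ conjugates this pair to a pair of translations determined by $\omega$ and $k$. The orbit of $0$ under these translations is dense, so the conjugacy is unique. Hence two limits differ by a linear change of variable on intervals that exhaust $\R$. Since both fix $-1$, they coincide.
\end{proof}

\begin{prop}\label{limit}
The extensions $H$ can be modified as in Remark \ref{freedom} so that $\Phi_i$ converges locally uniformly to a homeomorphism $\Phi_\infty$ of $\C$.
\end{prop}

\begin{proof}
We use two charts, one at the critical point and one at the critical value:
\[ A_i(w)=l_iw,\qquad A_i'(w)=F(0)+2\pi^2l_i^3w . \]
The maps $F_i=(A_i')^{-1}\circ F\circ A_i$ converge to $w^3$. Let $\nu_i=\nu\circ A_i$ and $\nu_i'=\nu\circ A_i'$.

\begin{claim}
The extensions can be chosen so that $\nu_i$ and $\nu_i'$ converge locally in measure on $\Hp$.
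\end{claim}

\begin{proof}[Proof of the Claim]
By Lemma \ref{hlim}, each set $Q_{n+k}$ converges in the first chart. The set $F^{-1}(Q_{n+k})$ is obtained from it by replacing $0$ with $F^{-q_{n+k}}(0)$, so $Q_{n+k}$ also converges in the second chart. Distinct points remain distinct. Hence, in both charts, the cells converge to polygons with the same combinatorics, and by \eqref{decay} these polygons tile $\Hp$. The same holds for the image cells, in the charts $w\mapsto\delta_nw$ and $w\mapsto\theta+\delta_nw$.

Fix a limit cell, and triangulate it and its image without adding vertices. For large $i$ and $i_0$, the triangulations give piecewise affine maps between the corresponding cells of indices $i$ and $i_0$, and between their images. These maps are affine on the edges, have dilatation close to one, and converge as $i\to\infty$. Fix a large $i_0$, and use them to transport the extension from index $i_0$ to each larger index. The boundary values are the required ones, the dilatation is at most twice that at index $i_0$, and the Beltrami coefficients converge almost everywhere on the limit cell.

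Enumerate the limit cells of both charts. At index $i$ make this replacement in the first $N_i$ of them, where $N_i\to\infty$ slowly. The two charts do not interfere, because $\|F(0)\|/l_i\to\infty$.
\end{proof}

\begin{claim}
With this choice, $\nu_i$ converges locally in measure on $\Hm$.
\end{claim}

\begin{proof}[Proof of the Claim]
We use the notation of Section \ref{sec:area} with $x_0=0$. In the first chart $\m$ is normalised spherical area. Given $\epsilon>0$, choose $k$ so that $\m(E_k)<\epsilon$ for all $i$. Let $m=n-k-p$, where $p$ is a large constant, and let $q=q_{m+1}$. By \eqref{decay}, on $U_k$ the function $r_m$ is at most $C\lambda^p$ and is bounded below independently of $i$. By increasing $k$, we may assume that $\D(0,l_i/\epsilon)\subset D_m'$.

We first bound the landing time. Suppose that $w\in\Hm\setminus E_k$ has not landed by time $Nq$. For each $0\le N'<N$, apply Lemma \ref{see}(3) to $w_{N'q}$ and pull back. This shows that $w$ sees the set of points that land at a time in $(N'q,(N'+1)q]$, with a constant independent of $i$, $N$ and $N'$. These $N$ sets are disjoint, so one of them has measure at most $1/N$. By Lemma \ref{see}(1), we can fix $N$ so that the set of such $w$ has measure less than $\epsilon$ for all large $i$.

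Let $X_i$ be the set of $u\in\Hm$ such that $A_i(u)\notin E_k$ and $A_i(u)$ lands by time $Nq$. Then $\Hm\setminus X_i$ has spherical measure at most $2\epsilon$. The same is therefore true of $\Hm\setminus\limsup X_i$.

We next write the landing map as a composition of boundedly many convergent maps. Suppose that $w\in D_m'\cup D_{m+1}'$ and that $w$ and $F(w)$ lie in $U_k\cap\Hm$. Let $T$ be the union of the six atoms of $\cP_m$ nearest to $0$, three on each side. Then $F(T)$ is also a union of six atoms. By Lemmas \ref{branch} and \ref{height}(2), $\re F(w)$ belongs to one of them, say $F^{-j}L_{m'}$ with $m'\in\{m,m+1\}$. Since $r_m(F(w))\le C\lambda^p$, Koebe's theorem gives $F(w)\in F^{-j}(D_{m'}')$. Hence the orbit stays in $\Hm$ up to the point $F^{j+1}(w)\in D_{m'}'$. We call this piece of orbit a \emph{transition}.

Since $F^{-j-1}(0)\in T$, we have $\|(j+1)\theta\|\le3\delta_m<\delta_{m-4}$, and so $j+1\ge q_{m-3}$. The ratio $q/q_{m-3}$ is bounded independently of $i$. Thus, for $u\in X_i$ with $|u|<1/\epsilon$, the orbit of $A_i(u)$ consists of a bounded number of transitions followed by one application of $F$.

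Consider the six univalent maps $g_{e,i}=(A_i')^{-1}\circ F^{-j}\circ A_i$, $1\le e\le6$, each defined on the corresponding disc $A_i^{-1}D_{m'}$. On the real diameter,
\[ g_{e,i}(x)=F_i\big(h_i^{-1}(h_i(x)+\tau_{e,i})\big), \]
where $\delta_n\tau_{e,i}$ is the image of $F^{-j-1}(0)\in T$ under $h$. In the coordinate $h$, the partition $F^{-1}\cP_m$ is obtained from $\cP_m$ by exchanging the two atoms adjacent to $0$. So for each $e$ the choice of $m'-m$ is eventually constant, and $\tau_{e,i}$ converges. By Lemma \ref{hlim}, normality and the identity theorem, $g_{e,i}$ converges locally uniformly to a univalent map.

Now let $u\in\limsup X_i$ with $|u|<1/\epsilon$. There is a word $e_1\dots e_r$, possibly empty, such that for infinitely many $i$ the landing map at $u$ is given in our charts by
\[ R_i=F_i\circ g_{e_r,i}^{-1}\circ F_i\circ\dots\circ g_{e_1,i}^{-1}\circ F_i . \]
The ends of the transitions lie in the smaller discs $A_i^{-1}D_{m'}'$. All the points produced by this composition come from $U_k$, so they stay a definite distance from $\R$. By Hurwitz's theorem, there is a neighbourhood of $u$ on which, for \emph{all} large $i$, the map $R_i$ is defined and is the landing map. On this neighbourhood $R_i$ converges to a locally univalent map into $\Hp$. Since $\nu_i=R_i^*\nu_i'$ there, the previous Claim shows that $\nu_i$ converges in measure near $u$. As $\epsilon$ is arbitrary, this holds for almost every $u\in\Hm$.
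\end{proof}

Let $\nu_\infty$ be the limit of $\nu_i$. By Corollary \ref{mean} and Fatou's lemma, it satisfies the hypothesis of David's theorem.

The maps $\Phi_i$ fix $0$ and $1$. By Corollary \ref{mean} and Lemma \ref{la}(2), they are locally uniformly bounded, and $|\Phi_i(u)-\Phi_i(u')|$ is bounded below for each pair $u\ne u'$. Consider the annuli of inner radius $2^{\pm j}$ and ratio $2$, centred in a given compact set. By Lemma \ref{la}(1), their images have moduli at least a constant times $1/j$. Since $\sum1/j=\infty$, the family is locally equicontinuous, and $\Phi_i(u)\to\infty$ as $u\to\infty$, uniformly in $i$. So every subsequence has a further subsequence converging to a homeomorphism of $\C$.

If $K_i$ is the dilatation of $\Phi_i$, then on every disc
\[ \int|D\Phi_i|^{3/2}\,dA\le\left(\int K_i^3\,dA\right)^{1/4}\left(\int J_{\Phi_i}\,dA\right)^{3/4} \]
is bounded. The derivatives therefore converge weakly along such a subsequence, and the limit is a $W^{1,1}_{loc}$ solution of the Beltrami equation with coefficient $\nu_\infty$. By David's theorem, two limits differ by a conformal automorphism of $\C$. This automorphism fixes $0$ and $1$, so the limit is unique.
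\end{proof}

\begin{coro}\label{cont}
Fix $t\in\R$, $m\in\N$, $M\ge1$ and $\epsilon>0$, and let $u_n(\omega)=\log W_{n,n+m}(t)$. There is a finite Borel partition of $\Sigma_M$ with the following property. For all $\omega,\omega'$, if $n,n'$ are even and large enough, and $\sigma^n\omega$ and $\sigma^{n'}\omega'$ belong to the same element of the partition, then
\[ |u_n(\omega)-u_{n'}(\omega')|\le\epsilon . \]
\end{coro}

\begin{proof}
Suppose that this fails for a sequence of partitions whose mesh tends to zero. We obtain pairs $(\omega^i,n_i)$ and $(\tilde\omega^i,\tilde n_i)$ that violate the inequality, and we may take $n_i,\tilde n_i$ as large as we wish in terms of $\omega^i$, $\tilde\omega^i$ and $i$. After passing to a subsequence, they form two scaling sequences with the same limit. Interlacing them gives a scaling sequence. Along it $W_{n,n+m}(t)$ converges to a positive limit, by Lemma \ref{hlim} and Proposition \ref{limit}. This is a contradiction.
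\end{proof}

\section{The pressure}\label{sec:pres}

We can now prove that the pressure exists and does not depend on the rotation number.

\begin{teo}\label{pressure}
There is a convex function $P:\R\to\R$ such that, for Lebesgue almost every $\theta$,
\[ \lim_{n\to\infty}\frac1n\log Z_n(t)=P(t) \]
locally uniformly in $t$. The slopes of $P$ lie in a compact subset of $(-\infty,0)$. In particular, $P$ has a unique zero $t_*$.
\end{teo}

\begin{proof}
Fix $t$ and an even $m$, and let $u_n$ be as in Corollary \ref{cont}. By Lemma \ref{geom}(1) and \eqref{slow}, we have $|u_n|\le C_{m,t}\Lambda_n^4$ for $n\ge n_1$. Given $\epsilon>0$, choose $M$ such that
\[ C_{m,t}\int_{\{\Lambda>M\}}\Lambda^4\,d\PP<\epsilon, \]
and take the partition given by Corollary \ref{cont}. We define a function $v$ that is constant on each of its elements. If some $\omega'$ visits the element at infinitely many even times, the value is a limit point of $u_{n'}(\omega')$ along those times. On the remaining elements, and outside $\Sigma_M$, we set $v=0$. Then, for every $\omega$ and all large even $n$,
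\[ |u_n(\omega)-v(\sigma^n\omega)|\le\epsilon+C_{m,t}\Lambda_n^4\,\mathbf 1_{\{\Lambda_n>M\}} . \]
The map $\sigma^m$ is ergodic. So, almost surely, all limit points of $\frac1N\sum_{j=1}^{N}u_{jm}$ are within $2\epsilon$ of $\int v\,d\PP$. Since $\epsilon$ is arbitrary, these averages converge almost surely to a constant $b_m$.

By Proposition \ref{add},
\[ |\log Z_{n+m}(t)-\log Z_n(t)-u_n|\le C(1+|t|)\Lambda_n^4, \]
where $C$ does not depend on $m$. Also $\log Z_{n+1}(t)-\log Z_n(t)=o(n)$. Summing along multiples of $m$, we see that almost surely all limit points of $\frac1n\log Z_n(t)$ are within
\[ \frac{C(1+|t|)}{m}\int\Lambda^4\,d\PP \]
of $b_m/m$. Letting $m\to\infty$ shows that the limit exists and is almost surely constant. We apply this to all rational $t$. Since the functions $\log Z_n$ are convex, the convergence is locally uniform on $\R$. The assertion on the slopes follows from Lemma \ref{geom}(3).
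\end{proof}

The next result says that the inscribed polygons become exponentially long. It is what extends the theorem of Graczyk and Jones to almost every rotation number.

\begin{prop}\label{long}
We have $P(1)>0$.
\end{prop}

\begin{proof}
By the triangle inequality, $S_N(I,1)$ and $Z_N(1)$ are non-decreasing in $N$. Fix $M$ with $\PP(\Sigma_M)>0$.

\begin{claim}
There exist an even $m$ and $\epsilon>0$ such that, for every $\omega$ and all large even $n$ with $\Lambda_n\le M$, every long atom $I\in\cP_n$ satisfies $S_{n+m}(I,1)\ge1+\epsilon$.
\end{claim}

\begin{proof}[Proof of the Claim]
Otherwise there are a scaling sequence and long atoms $I_i\in\cP_{n_i}$ with $S_{n_i+2i}(I_i,1)<1+1/i$. Let $\gamma=\Phi_\infty\circ h_\infty^{-1}$. Consider the univalent maps of Lemma \ref{geom}(2) that send $\Phi(L_{n_i})$ onto $\Phi(I_i)$. After rescaling their domains and normalising their values by affine maps, a subsequence converges to a univalent map $G$ on a neighbourhood of $\gamma([-1,0])$. The arc $G\circ\gamma([-1,0])$ has arbitrarily fine partitions for which the diameters of the pieces add up to at most its own diameter. Its length is thus at most its diameter, so it is a straight segment. Hence $\gamma((-1,0))$ is a regular analytic arc.

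Let $v_1,v_2\in(0,1)$ be the limits of $\delta_{n+1}/\delta_n$ and $\delta_{n+2}/\delta_n$. Apply Lemma \ref{geom}(2) to the branch $F^{-q_{n+2}}$ on $D_{n+2}$, and pass to the limit. We obtain a univalent map $G_2$ such that
\[ G_2(\gamma(x))=\gamma(x-v_2)\quad\text{for $x$ near }0 . \]
So $\gamma$ also traces a regular analytic arc near $\gamma(0)=0$.

Now do the same with the branch $F^{-(q_{n+1}-1)}=F\circ F^{-q_{n+1}}$ on $D_n$. We have
\[ f_\theta(c_\theta e^{2\pi iv})=f_\theta(c_\theta)\big(1-(e^{2\pi iv}-1)^2\big) \]
and $d(L_n)\to0$. Hence, after an affine normalisation of the values, the polynomial converges to the squaring map. We obtain a univalent map $G_1$ such that
\[ G_1(\gamma(x-v_1))=\gamma(x)^2\quad\text{for $x$ near }0 . \]
The left side traces a regular arc, so it approaches $0$ from opposite directions as $x\to0^+$ and $x\to0^-$. The right side approaches $0$ from the same direction in both cases. This is a contradiction.
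\end{proof}

The short atom $F^{-j}L_{n+1}$ is adjacent to the long atom $F^{-j}L_n$. So, by Lemma \ref{geom}(1), when $\Lambda_n\le M$ the long atoms contribute a definite proportion of $Z_n(1)$. At the times in the Claim we therefore have $Z_{n+m}(1)\ge(1+\epsilon')Z_n(1)$, for a fixed $\epsilon'>0$. Almost surely these times have positive frequency among the multiples of $m$. The result follows from the monotonicity of $Z_n(1)$.
\end{proof}

\section{Multifractal analysis of harmonic measure}

Let $\mu_\theta$ be the harmonic measure of $\Delta_\theta$ seen from $0$. It is the unique invariant probability measure on the boundary. Consider the level sets
\[ X_\theta(\alpha)=\left\{z\in\partial\Delta_\theta:\lim_{r\to0}\frac{\log\mu_\theta(\D(z,r))}{\log r}=\alpha\right\}. \]
Let $\beta=\pi^2/(12\log2)$ be L\'evy's constant, so that $\delta_n=e^{-n\beta+o(n)}$ for almost every $\theta$. Let
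\[ \chi_{\min}=-\lim_{t\to\infty}\frac{P(t)}t,\qquad\chi_{\max}=-\lim_{t\to-\infty}\frac{P(t)}t . \]

\begin{teo}\label{spectrum}
For Lebesgue almost every $\theta$, the following holds for all $\alpha>0$. If $\beta/\alpha\notin[\chi_{\min},\chi_{\max}]$, then $X_\theta(\alpha)$ is empty. If $-\beta/\alpha$ is the slope of a supporting line of $P$, and in particular if $\beta/\alpha\in(\chi_{\min},\chi_{\max})$, then every non-degenerate arc $J\subset\partial\Delta_\theta$ satisfies
\[ \dim_H\big(X_\theta(\alpha)\cap J\big)=\min_{t\in\R}\left(t+\frac{\alpha}{\beta}P(t)\right). \]
\end{teo}

\begin{proof}
Let $d_n(x)=d(I_n(x))$. By Lemma \ref{geom}, uniformly in $x$, we have $-\log d_n(x)\asymp n$ and $d_{n+1}(x)=e^{o(n)}d_n(x)$. The diameters of neighbouring atoms also agree up to a factor $e^{o(n)}$. Moreover,
\begin{equation}\label{balls}
\begin{gathered}
\Phi(\R)\cap\D\big(\Phi(x),e^{-Y_n}d_n(x)\big)\subset\Phi\big(I_n(x)^*\big),\\
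\Phi(I_n(x))\subset\D\big(\Phi(x),2d_n(x)\big).
\end{gathered}
\end{equation}
Every atom of $\cP_n$ has harmonic measure $\delta_n$ or $\delta_{n+1}$. It follows that the point corresponding to $x$ belongs to $X_\theta(\alpha)$ if and only if
\begin{equation}\label{exponent}
\lim_{n\to\infty}-\frac1n\log d_n(x)=\chi,\qquad\text{where }\chi=\beta/\alpha .
\end{equation}

We begin with the upper bound. For any $t$ and large $n$, the number of atoms $I\in\cP_n$ with $|\frac1n\log d(I)+\chi|\le\epsilon$ is at most
\[ \exp\big(n(P(t)+t\chi+(1+|t|)\epsilon)\big). \]
If $\chi\notin[\chi_{\min},\chi_{\max}]$, then $P(t)+t\chi<0$ for some $t$, and the level set is empty. Otherwise, using these atoms as covers, we get $\dim_HX_\theta(\alpha)\le(P(t)+t\chi)/\chi$ for every $t$.

For the lower bound we use a Moran construction. Let $t$ be a point where $P$ has a supporting line of slope $-\chi$, and let $\epsilon>0$. Choose points $t_1<t<t_2$ at which $P$ is differentiable, and let $\chi_e=-P'(t_e)$. Then $\chi_2\le\chi\le\chi_1$. If $t_1,t_2$ are close enough to $t$, then
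\begin{equation}\label{near}
P(t_e)+t_e\chi_e\ge P(t)+t\chi_e-\epsilon,\qquad e=1,2 .
\end{equation}

Choose an increasing sequence of levels $k_j$ such that $N_j=k_{j+1}-k_j$ tends to infinity and $N_j/k_j$ tends to zero sufficiently slowly. By Proposition \ref{add} and Theorem \ref{pressure},
\[ \frac1{N_j}\log S_{k_{j+1}}(I,s)\longrightarrow P(s), \]
locally uniformly in $s$ and uniformly in $I\in\cP_{k_j}$. Apply Chebyshev's inequality with $s$ slightly larger and slightly smaller than $t_e$. It shows that there are $\epsilon_j\to0$ such that the atoms $I'\subset I$ of $\cP_{k_{j+1}}$ with
\begin{equation}\label{keep}
\left|\frac1{N_j}\log\frac{d(I)}{d(I')}-\chi_e\right|\le\epsilon_j
\end{equation}
carry at least half of $S_{k_{j+1}}(I,t_e)$. The number of these atoms is therefore at least $\exp(N_j(P(t_e)+t_e\chi_e-o(1)))$.

Since $\chi_2\le\chi\le\chi_1$, we can choose $e_j\in\{1,2\}$ inductively so that
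\[ \sum_{j'<j}N_{j'}\chi_{e_{j'}}=\chi k_j+o(k_j). \]
Start from an atom whose image lies in $J$. At step $j$ keep the atoms that satisfy \eqref{keep} with $e=e_j$, and divide the mass of their parent equally among them. This defines a compact set carrying a probability measure. Every point of this set satisfies \eqref{exponent}, because $k_{j+1}/k_j\to1$. By \eqref{near}, every atom of level $n$ has mass at most
\[ \exp\big(-n(P(t)+t\chi-\epsilon)+o(n)\big). \]
By \eqref{balls}, the image measure has lower pointwise dimension at least $(P(t)+t\chi-\epsilon)/\chi$ at every point of its support. We apply the mass distribution principle and let $\epsilon\to0$.
\end{proof}

\section{A Bowen formula for the boundary}

We now combine the previous results to obtain the dimension of a typical boundary.

\begin{teo}\label{main}
The zero $t_*$ of $P$ satisfies $1<t_*<2$. For Lebesgue almost every $\theta$,
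\[ \dim_H\partial\Delta_\theta=\dim_B\partial\Delta_\theta=t_*, \]
and the same holds for every non-degenerate arc of $\partial\Delta_\theta$.
\end{teo}

\begin{proof}
Choose $\alpha$ so that $-\beta/\alpha$ is the slope of a supporting line of $P$ at $t_*$. The minimum in Theorem \ref{spectrum} is then attained at $t_*$, and equals $t_*$. Hence every non-degenerate arc has Hausdorff dimension at least $t_*$.

Now let $t>t_*$, so that $\sum_nZ_n(t)<\infty$. Given a small $r>0$, subdivide the atoms until their $d$-diameter is at most $r$ for the first time. By Lemma \ref{geom}(3), this happens at levels $n\asymp\log(1/r)$. By Lemma \ref{geom}(1), the resulting atoms satisfy $d(I)\ge e^{-Y_{n-1}}r=r^{1+o(1)}$. They cover the circle, and their number is at most $r^{-t-o(1)}\sum_nZ_n(t)$. Thus the upper box dimension is at most $t_*$.

Proposition \ref{long} gives $t_*>1$. Finally, two points whose images under $h$ are within $\delta_{n+1}$ of each other lie in the same atom of $\cP_n$ or in adjacent ones. By Lemma \ref{geom}(3) and L\'evy's theorem, $\Phi\circ h^{-1}$ is H\"older continuous. So the Riemann map of $\Delta_\theta$ has H\"older boundary values, and is therefore H\"older on the closed disc. The boundary of a simply connected domain with a H\"older Riemann map has Hausdorff dimension less than two \cite{jm}. Hence $t_*<2$.
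\end{proof}

\begin{rem}
The spectrum in Theorem \ref{spectrum} is not reduced to a point. Indeed, $P(0)=\beta$. If $\chi_{\min}=\chi_{\max}=\chi$, then $P(t)=\beta-\chi t$, and \eqref{exponent} holds for every $x$. Harmonic measure would then have dimension $\beta/\chi=t_*>1$. This is impossible, since by Makarov's theorem \cite{ma} the harmonic measure of a Jordan domain has dimension one.
\end{rem}

\end{document}
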